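\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{defini}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\newcommand{\rz}{\mathbb{R}}
\newcommand{\nz}{\mathbb{N}}
\newcommand{\cz}{\mathbb{C}}
\newcommand{\hz}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\skp}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}

\title{\sc Small Eigenvalues of Generalized Maxwell Operators on Positively Curved Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Gromov's bound for the Betti numbers does not extend from the kernel of the Hodge Laplacian
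to its low eigenvalues. Every sphere of dimension $N\geq8$ carries positively curved metrics of diameter one
with arbitrarily many arbitrarily small eigenvalues on $q$-forms for all $2\leq q\leq N-2$.
This range of $q$ is optimal. The same method gives small eigenvalues on non-collapsed Ricci-flat manifolds,
which answers a question of Honda and Mondino in dimensions $N\geq6$.\\
\\
{\bf AMS MSC-Classifications } 58J50, 53C20, 53C25, 35Q61
\end{abstract}

\tableofcontents

\section{Introduction}

A basic task of spectral geometry is to control the low eigenvalues of the Hodge Laplacian by curvature.
Let $M$ be a closed Riemannian manifold of dimension $N$ and diameter at most $D$.
If its curvature operator is bounded below by $-1$, then the Bochner technique bounds the number of
eigenvalues in any interval $[0,\Lambda]$ in terms of $N$, $D$ and $\Lambda$; see the survey \cite{berard}.
If only the sectional curvature is bounded below by $-1$, then Gromov's theorem \cite{gromov} still bounds
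the Betti numbers, that is, the multiplicity of the eigenvalue zero.
It is natural to ask for a common generalization: do $N$, $D$ and a lower bound for the sectional curvature
control the number of eigenvalues in $[0,\Lambda]$, at least for some small $\Lambda=\Lambda(N,D)>0$?
To our knowledge this has been open. We answer it in the negative:

{\sf Let $N\geq8$. On the sphere $S^N$ there is a sequence of smooth metrics with positive sectional curvature
and diameter one along which, for every $k\in\nz$ and every $2\leq q\leq N-2$, the $k$-th eigenvalue of the
Hodge Laplacian on $q$-forms tends to zero.}
(Section \ref{results} has the precise statements.)

None of these eigenvalues is zero, since the manifold is a sphere. In the remaining ranks the Bochner formula
excludes such examples. We do not know what happens for $N=5,6,7$.

A second question concerns the first positive eigenvalue. Colbois and Courtois \cite{cc} bounded it below
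in terms of the dimension, the diameter, the volume and a two-sided bound for the sectional curvature.
Honda and Mondino \cite[Question 2.3]{hmgap} asked what happens if sectional curvature is replaced by Ricci curvature.
They showed that the bound survives in dimension four \cite{hmfour,hmgap}.
We show that it fails in every dimension $N\geq6$, even for Ricci-flat metrics.

We treat both questions as problems for the time-harmonic generalized Maxwell equations
$$\dd E+\mathrm{i}\omega H=0\quad,\qquad\delta H+\mathrm{i}\omega E=0$$
and our argument resembles the scheme by which Kuhn and Pauly \cite{kp} prove regularity up to the boundary.
They absorb the metric into a material law $\eps$ and estimate a field by testing it against forms
that have potentials, using the Hodge-Helmholtz decomposition. Once the tangential derivatives are under control,
they read off the normal derivatives from the two equations.
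A similar testing and splitting appear here, where we construct fields instead of estimating them.
We choose fields whose tangential derivatives are negligible. What remains is a one-dimensional
Maxwell system in the normal variable $t$, with a scalar medium $\eps(t)$ made by the geometry.
It has many low frequencies if $\eps$ oscillates often between values much larger than $1/t$ and much smaller than $t$.
No theorem of \cite{kp} is needed.

The main point is that positive curvature allows such media. Our slices are $7$-spheres, on which the fibres of the
Hopf fibration $S^3\to S^7\to S^4$ have size $a(t)$ and the base has size $b(t)$. One of the resulting media is $\eps=a^3/b^4$.
To make it oscillate, $a$ and $b$ must take turns in growing faster. This costs curvature of order $t^{-2}$,
which is paid for by the curvature $a^2/b^4$ of the mixed planes in the slice.
The tangential derivatives have relative size $a^3/b^4$. This can be tiny while $a^2/b^4$ is huge.

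Small eigenvalues under collapse were found by Colbois and Courtois \cite{cc}, and Lott \cite{lottsmooth,lottsing}
analysed them under two-sided curvature bounds, where their number is bounded.
The work closest to ours is that of Takahashi \cite{takahashi} and Lott \cite{lottremark}.
They shrink the orbits of a group action, which preserves a lower curvature bound, and obtain a fixed finite number
of small eigenvalues from each action. Ann\'e and Takahashi \cite{atsmall} obtain arbitrarily many under a lower curvature bound,
but they normalize the volume and do not bound the diameter.
Upper eigenvalue bounds are given in \cite{lottalex}, and lower bounds involving the injectivity radius in \cite{bmt}.
Metrics built from Hopf fibrations with slowly varying warping functions are familiar from the study of
Ricci curvature, see e.g.\ \cite[Section 8]{chco}. Small eigenvalues caused by conical degenerations,
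without curvature constraints, are studied in \cite{atcone}. Our Ricci-flat example is the well known conifold degeneration
of the quintic \cite{cgh}, and here we rely on the theorems of Rong and Zhang \cite{rz} and of Hein and Sun \cite{hs}.

\section{Preliminaries and definitions}

All manifolds are oriented, and all metrics and forms are smooth and real. We write $\norm{\,\cdot\,}$ for the
$\mathrm{L}^2$-norm, $\sec$ for the sectional curvature and $-\delta$ for the formal adjoint of $\dd$.

Let $M$ be a closed Riemannian manifold of dimension $N$. By the Hodge-Helmholtz decomposition every $q$-form
is an orthogonal sum $E=E_0+E_c$, where $E_0$ is closed and $E_c$ is co-exact.
For $0\leq q\leq N-1$ the positive Maxwell eigenfrequencies are
\begin{equation}\label{minmax}
\omega^q_k:=\min_V\max_{0\neq E\in V}\frac{\norm{\dd E}}{\norm{E}}\quad,\qquad k\in\nz\quad,
\end{equation}
where $V$ runs through the $k$-dimensional spaces of co-exact $q$-forms.
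The positive eigenvalues of the Hodge Laplacian on $q$-forms are the numbers $(\omega^q_k)^2$ together with the
numbers $(\omega^{q-1}_k)^2$. The map $E\mapsto*\dd E$ shows
\begin{equation}\label{dual}
\omega^q_k=\omega^{N-1-q}_k\quad.
\end{equation}

\begin{defini}
Let $E$ and $\Psi$ be compactly supported forms of ranks $q$ and $N-1-q$ on an $N$-dimensional Riemannian manifold.
We call $(E,\Psi)$ a {\sf linked pair of rank} $q$ if $\int E\wedge\dd\Psi\neq0$, and then we put
$$Q(E,\Psi):=\frac{\norm{\dd E}\,\norm{\dd\Psi}}{\big|\int E\wedge\dd\Psi\big|}\quad.$$
The {\sf support} of the pair is $\supp E\cup\supp\Psi$.
\end{defini}

By Stokes' theorem $(\Psi,E)$ is then linked as well, with the same $Q$.
The denominator does not involve the metric. So if two metrics satisfy $\tilde g/2\leq g\leq\tilde g$ on the support,
their values of $Q$ agree up to a factor that is bounded in terms of $N$.

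The next lemma is a dual form of the variational principle of Cheeger and Dodziuk \cite{dodziuk}.

\begin{lem}\label{pairing}
If a closed manifold carries $k$ linked pairs $(E_i,\Psi_i)$ of rank $q$ with pairwise disjoint supports
and $Q(E_i,\Psi_i)\leq\eta$, then $\omega^q_k\leq\eta$.
\end{lem}

\begin{proof}
We normalize so that $\norm{\dd E_i}=\norm{\dd\Psi_i}=1$ and $\int E_i\wedge\dd\Psi_i\geq1/\eta$.
For $x\in\rz^k$ let $E:=\sum x_iE_i$ and $\Psi:=\sum x_i\Psi_i$. Then $\norm{\dd E_c}=\norm{\dd E}=|x|=\norm{\dd\Psi}$.
The closed part of $E$ pairs to zero with $\dd\Psi$, and hence
$$|x|^2/\eta\leq\int E\wedge\dd\Psi=\int E_c\wedge\dd\Psi\leq\norm{E_c}\,|x|\quad.$$
Thus the forms $E_c$ fill a $k$-dimensional space on which $\norm{\dd E_c}\leq\eta\norm{E_c}$, and \eqref{minmax} applies.
\end{proof}

\begin{lem}\label{product}
Let $(E,\Psi)$ be a linked pair on $Y$. Let $\phi$ be an eigenform of the Hodge Laplacian on a closed manifold $F$,
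with $\norm{\phi}=1$ and eigenvalue $\lambda\geq0$. Then $(E\wedge\phi,\Psi\wedge*\phi)$ is linked on the
Riemannian product $Y\times F$, and
$$Q(E\wedge\phi,\Psi\wedge*\phi)^2\leq
\frac{\big(\norm{\dd E}^2+\lambda\norm{E}^2\big)\big(\norm{\dd\Psi}^2+\lambda\norm{\Psi}^2\big)}
{\big|\int_YE\wedge\dd\Psi\big|^2}\quad.$$
\end{lem}

\begin{proof}
We have $\int_F\phi\wedge*\phi=1$, and $\phi\wedge\dd*\phi=0$ because its rank exceeds $\dim F$.
So the denominator of $Q$ is unchanged. For the numerator we use the product rule, whose two terms are orthogonal,
and $\norm{\dd\phi}^2+\norm{\dd*\phi}^2=\lambda$.
\end{proof}

Next consider a cylinder $I\times F$ over a closed manifold $F$, with a metric $\dd t^2+g_t$.
Let $\norm{\,\cdot\,}_t$ be the norm on the slice $(F,g_t)$, and let a prime denote $\dd/\dd t$.
Take functions $f,h$ with compact support in $I$ and forms $\phi,\psi$ on $F$ whose ranks add up to $\dim F$.
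The form $\dd(f\phi)$ has tangential part $f\,\dd\phi$ and normal part $f'\dd t\wedge\phi$. Therefore
\begin{equation}\label{split}
\begin{split}
\norm{\dd(f\phi)}^2&=\int_I\big(f'^2\norm{\phi}_t^2+f^2\norm{\dd\phi}_t^2\big)\,\dd t\quad,\\
\Big|\int f\phi\wedge\dd(h\psi)\Big|&=\Big|\int_Ifh'\,\dd t\Big|\,\Big|\int_F\phi\wedge\psi\Big|\quad.
\end{split}
\end{equation}

Our slice will be the unit sphere $S^7\subset\hz^2$. Multiplication by the three imaginary units gives orthonormal
Killing fields $\xi_1,\xi_2,\xi_3$, which span the vertical spaces of the Hopf fibration $S^7\to S^4$.
Let $\theta_1,\theta_2,\theta_3$ be the dual $1$-forms. The round metric is $g_V+g_H$, with vertical part
$g_V:=\theta_1^2+\theta_2^2+\theta_3^2$ and horizontal part $g_H$.
Let $u$ be the pullback of the volume form of the base. This is a closed horizontal $4$-form of length one.
Since $H^4(S^7)=0$, we can fix a $3$-form $\gamma$ with $\dd\gamma=u$. We also put $v:=\dd\theta_1$.
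The contractions of $u$ and $v$ with $\xi_1$ vanish, and
\begin{equation}\label{hopf}
\int_{S^7}\gamma\wedge u\neq0\quad,\qquad\int_{S^7}\theta_1\wedge v\wedge u\neq0\quad.
\end{equation}
Indeed, the first integral is a non-zero multiple of the Hopf invariant of the Hopf map.
The second integrand is $\pm2$ times the volume form, because $[\xi_2,\xi_3]=\pm2\xi_1$.

Finally we recall Cheeger's deformation \cite{cheeger}. Let a torus $T^l$ act isometrically on $(M,g)$,
generated by the $2\pi$-periodic Killing fields $\zeta_1,\dots,\zeta_l$. Give $T^l$ the product metric with circles of radius $\sigma>0$.
The quotient of $M\times T^l$ by the diagonal action is $M$ with a new metric $g_\sigma$, given on covectors by
\begin{equation}\label{cheeger}
g_\sigma^{-1}=g^{-1}+\sigma^{-2}\sum_{i=1}^l\zeta_i\otimes\zeta_i\quad.
\end{equation}
In particular $g_\sigma\leq g$. The horizontal spaces of the quotient map project injectively into $TM$.
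So by O'Neill's formula \cite[Chapter 9]{besse} $g_\sigma$ has positive sectional curvature if $g$ has.

\section{Small eigenvalue theorems}\label{results}

\begin{theo}\label{sphere}
Let $N\geq8$, $k\in\nz$ and $\eta>0$.
\begin{itemize}
\item[\rm\bf (i)] There is a metric on $S^N$ with $\sec>0$ and $\diam=1$ such that
$$\omega^q_k\leq\eta\qquad\text{for all}\quad2\leq q\leq N-3\quad.$$
\item[\rm\bf (ii)] There is a metric on $S^N$ with $\sec\geq1$ such that
$$\omega^q_k\leq\eta\qquad\text{for all}\quad q\in\{3,4,N-5,N-4\}\quad.$$
\end{itemize}
\end{theo}

\begin{theo}\label{ricciflat}
Let $N\geq6$. There are a closed $N$-dimensional manifold and a sequence of Ricci-flat metrics on it,
with volume one and bounded diameters, along which
$$\omega^q_1\to0\qquad\text{for all}\quad2\leq q\leq N-3\quad.$$
\end{theo}

\begin{rem}\label{sharp}
The range of $q$ in Theorem \ref{sphere} {\rm(i)} is optimal. If $\Ric\geq-(N-1)$ and $\diam\leq D$, then the Bochner
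technique bounds the number of eigenvalues in $[0,\Lambda]$ on functions and $1$-forms in terms of $N$, $D$ and $\Lambda$
\cite{berard}. By \eqref{dual} this covers $\omega^q_k$ for $q\in\{0,1,N-2,N-1\}$, and so all ranks if $N\leq4$.
The dimensions $5,6,7$ in Theorem \ref{sphere} and the dimension $5$ in Theorem \ref{ricciflat} are not decided here.
\end{rem}

\section{Proofs}

\subsection{Spheres of positive curvature}

\begin{proof}[\bf Proof of Theorem \ref{sphere}]
In this proof $c$ denotes positive constants that depend only on $N$. We put $j:=N-8$ and write
$$S^N=\big\{(\sin t\cdot p_1,\cos t\cdot p_2)\;:\;0\leq t\leq\pi/2\,,\;p_1\in S^7\,,\;p_2\in S^j\big\}\quad.$$
With the round metric $\bar g$ of $S^j$ we consider metrics on $S^N$ of the form
\begin{equation}\label{ansatz}
g=\dd t^2+a(t)^2g_V+b(t)^2g_H+\cos^2t\;\bar g\quad,\qquad0<a\leq b\leq\sin t\quad(t>0)\quad.
\end{equation}
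Such a metric is dominated by the round one, so its diameter is at most $\pi$.
If $j=0$, we place all test forms over one of the two points of $S^0$ and omit everything that refers to $S^j$.

We introduce the scalar media
$$\eps_m:=a^mb^{-4}\quad,\qquad m=2,3\quad.$$
For functions $f,h$ with compact support in $(0,\pi/4)$ and $|\int fh'\,\dd t|=1$ we put
$$A_m(f,h):=\int f'^2\eps_m^{-1}\,\dd t\int h'^2\eps_m\,\dd t\quad,\qquad
B(f,h):=\int f^2\eps_3\,\dd t\int h'^2\eps_3\,\dd t\quad.$$
We first turn $f,h$ into linked pairs on $S^N$ that are supported where $t\in\supp f\cup\supp h$.
Let $Y:=(0,\pi/4)\times S^7$.

\medskip\noindent{\it Pairs for the metric $g$.}
Give $Y$ the metric $\dd t^2+a^2g_V+b^2g_H$. The volume element of a slice is $a^3b^4$ times the round one.
We have $|u|=b^{-4}$, and $|\gamma|\leq ca^{-3}$ because $a\leq b$. Hence
$$\norm{\gamma}_t^2\leq c\,\eps_3^{-1}\quad,\qquad\norm{\dd\gamma}_t^2=\norm{u}_t^2=c\,\eps_3\quad,\qquad\dd u=0\quad.$$
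By \eqref{split} and \eqref{hopf} the pairs $(f\gamma,hu)$ and $(hu,f\gamma)$ are linked on $Y$ and satisfy
\begin{equation}\label{Qone}
Q^2\leq c\big(A_3(f,h)+B(f,h)\big)\quad.
\end{equation}
We apply Lemma \ref{product} with a constant function $\phi$ on $S^j$. Since $1/2\leq\cos^2t\leq1$ on $Y\times S^j$,
the metric $g$ lies there between the product metric and half of it.
So we obtain linked pairs of ranks $3$ and $4$ on $(S^N,g)$ that satisfy \eqref{Qone}.

\medskip\noindent{\it Pairs for a Cheeger deformation of $g$.}
Write $\rz^{j+1}$ as $\cz^l$ or $\cz^l\oplus\rz$, and let $\zeta$ be the Killing field of $S^j$ given by scalar multiplication on $\cz^l$.
Then $\xi_1$ and $\zeta$ generate an isometric torus action on $(S^N,g)$. Let $g_\sigma$ be the corresponding
deformation of $g$, and let $\bar g_\sigma$ be the deformation of $\bar g$ along $\zeta$.
We keep $g$, $f$, $h$ fixed and let $\sigma\to0$. The constants in the $O$-symbols below may depend on $g$, $f$, $h$.

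By \eqref{cheeger} the deformation replaces the coefficient $a^2$ of $\theta_1^2$ by $(a^{-2}+\sigma^{-2})^{-1}$.
On the factor $S^j$ the inverse metric becomes $\cos^{-2}t\;\bar g^{-1}+\sigma^{-2}\zeta\otimes\zeta$. Nothing else changes.
Therefore, for small $\sigma$ and $t\in\supp f\cup\supp h$,
\begin{equation}\label{compare}
\tfrac12(\hat g_\sigma+\bar g_\sigma)\leq g_\sigma\leq\hat g_\sigma+\bar g_\sigma\quad,\qquad
\hat g_\sigma:=\dd t^2+\sigma^2\theta_1^2+a^2(\theta_2^2+\theta_3^2)+b^2g_H\quad.
\end{equation}
On $(Y,\hat g_\sigma)$ the volume element of a slice is $\sigma a^2b^4$ times the round one, and $|\theta_1|=1/\sigma$.
A form whose contraction with $\xi_1$ vanishes has a pointwise length independent of $\sigma$.
In particular $|v|\leq ca^{-2}$ and $|u|=b^{-4}$. Thus
\begin{align*}
\norm{v}_t^2&\leq c\,\sigma\eps_2^{-1}\quad,&\norm{\theta_1\wedge u}_t^2&\leq c\,\sigma^{-1}\eps_2\quad,\\
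\norm{\theta_1\wedge v}_t^2&\leq c\,\sigma^{-1}\eps_2^{-1}\quad,&\norm{u}_t^2&\leq c\,\sigma\eps_2\quad.
\end{align*}
The forms $v$ and $u$ are closed. The other two tangential derivatives are $\dd(\theta_1\wedge u)=v\wedge u$ and
$\dd(\theta_1\wedge v)=v\wedge v$, and their squared slice norms are $O(\sigma)$.

By \eqref{split} and \eqref{hopf} the pairs
$$(fv\,,\,h\,\theta_1\wedge u)\qquad\text{and}\qquad(f\,\theta_1\wedge v\,,\,hu)$$
are linked on $Y$, and the denominator of $Q$ is an absolute constant. Together with the reversed pairs they have
the ranks $2,3,4,5$. In each pair $(E,\Psi)$ exactly one member contains the factor $\theta_1$. Hence \eqref{split} gives
\begin{equation}\label{sizes}
\norm{\dd E}^2\norm{\dd\Psi}^2\leq c\,A_2(f,h)+O(\sigma^2)\quad,\qquad
\big(\norm{E}+\norm{\dd E}\big)\big(\norm{\Psi}+\norm{\dd\Psi}\big)=O(1)\quad.
\end{equation}

Now let $2\leq q\leq N-3=j+5$. By Lemma \ref{factor} we can write $q=q_0+p$ with $q_0\in\{2,3,4,5\}$, such that
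$(S^j,\bar g_\sigma)$ has an eigenform of rank $p$ whose eigenvalue tends to zero with $\sigma$.
We multiply the pair of rank $q_0$ by this eigenform as in Lemma \ref{product}.
By \eqref{compare} and \eqref{sizes} we get linked pairs of rank $q$ on $(S^N,g_\sigma)$ with
\begin{equation}\label{Qtwo}
\limsup_{\sigma\to0}Q^2\leq c\,A_2(f,h)\quad.
\end{equation}

It remains to solve a one-dimensional model problem.

\begin{lem}\label{model}
Let $k\in\nz$ and $\vartheta>0$. There are a smooth metric \eqref{ansatz} on $S^N$ with $\sec\geq1/8$ and functions
$f_i,h_i$, $i=1,\dots,k$, with compact supports in $(0,\pi/4)$, such that the sets $\supp f_i\cup\supp h_i$ are
pairwise disjoint and
$$\Big|\int f_ih_i'\,\dd t\Big|=1\quad,\qquad A_2(f_i,h_i)\,,\;A_3(f_i,h_i)\,,\;B(f_i,h_i)\leq64\,\vartheta^2\quad.$$
\end{lem}

\begin{proof}
We use the variables $r:=\sin t$ and $x:=\log r\in(-\infty,0]$, and a dot denotes $\dd/\dd x$.
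We will prescribe the growth exponents $\alpha:=\dot a/a$ and $\beta:=\dot b/b$. Let
$$\mathcal R:=\big[\tfrac18,\tfrac78\big]\times\big[\tfrac18,\tfrac12\big]\quad,\qquad
P_-:=\big(\tfrac18,\tfrac12\big)\quad,\qquad P_+:=\big(\tfrac78,\tfrac18\big)\quad.$$

\noindent{\it Step 1: The oscillating part.}
We construct a smooth curve $(\alpha_0,\beta_0):(-\infty,0]\to\mathcal R$ from right to left.
It rests alternately at $P_-$ and $P_+$, and it travels between them with $|\dot\alpha_0|,|\dot\beta_0|\leq1/32$. Put
$$w_m(x):=\exp\int_0^x(m\alpha_0-4\beta_0)\quad,\qquad m=2,3\quad.$$
During a rest at $P_-$ the derivative of $\log(rw_m)$ is $m/8-1\leq-5/8$. So $rw_m$ grows exponentially towards the left.
During a rest at $P_+$ the derivative of $\log(w_m/r)$ is $7m/8-3/2\geq1/4$. So $w_m/r$ decays exponentially towards the left.
We make each rest long enough in turn. This gives disjoint closed intervals $I_1,I_2,\dots,I_{4k}\subset(-\infty,-1]$ of length one,
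numbered from right to left, such that for both values of $m$
\begin{equation}\label{osc}
\frac{1}{rw_m}\leq\vartheta\quad\text{on }I_n\text{ for odd }n\quad,\qquad
\frac{w_m}{r}\leq\vartheta\quad\text{on }I_n\text{ for even }n\quad.
\end{equation}
Then the curve returns to $P_-$ and stays there. We fix $x_0$ to the left of $I_{4k}$ such that
$(\alpha_0,\beta_0)=P_-$ on $(-\infty,x_0+1]$.

Let $f_i$ equal one between $I_{4i-1}$ and $I_{4i-3}$ and vanish outside the convex hull of these two intervals.
Define $h_i$ in the same way with $I_{4i}$ and $I_{4i-2}$. We can arrange $|\dot f_i|,|\dot h_i|\leq2$.
The supports belonging to different $i$ are disjoint, and they lie in $\{x_0\leq x\leq-1\}\subset\{0<t<\pi/4\}$.
Since $f_i=0$ on $I_{4i}$ and $f_i=1$ on $I_{4i-2}$, we have $\int f_ih_i'\,\dd t=-1$.
From $x'=\cot t\leq1/r$ and \eqref{osc} we get
\begin{equation}\label{cheap}
\int\frac{f_i'^2}{w_m}\,\dd t\leq\int\frac{\dot f_i^2}{rw_m}\,\dd x\leq8\vartheta\quad,\qquad
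\int h_i'^2w_m\,\dd t\leq\int\dot h_i^2\,\frac{w_m}{r}\,\dd x\leq8\vartheta\quad.
\end{equation}

\noindent{\it Step 2: Closing up.}
We fix a number $y_*>4$ and a smooth curve $(\alpha_*,\beta_*):\rz\to\rz^2$ such that
\begin{itemize}
\item $\alpha_*=\beta_*=1$ on $(-\infty,0]$,
\item $\alpha_*=\beta_*$ is non-increasing on $[0,1]$ and equals $1/2$ on $[1,4]$,
\item $\beta_*=1/2$ and $-1/300\leq\dot\alpha_*\leq0$ on $[4,\infty)$,
\item $(\alpha_*,\beta_*)=P_-$ on $[y_*,\infty)$.
\end{itemize}
For a parameter $L>y_*-x_0$ we define a smooth curve by
$$(\alpha,\beta)(x):=\begin{cases}(\alpha_*,\beta_*)(x+L)&,\quad x\leq x_0\quad,\\
(\alpha_0,\beta_0)(x)&,\quad x_0\leq x\leq0\quad,\end{cases}$$
and we put
$$a:=\exp\Big(-L+\int_{-L}^x\alpha\Big)\quad,\qquad b:=\exp\Big(-L+\int_{-L}^x\beta\Big)\quad,\qquad\tau:=a/b\quad.$$
Then $a=b=r$ for $x\leq-L$, and $b\leq r$ everywhere. The metric \eqref{ansatz} differs from the round metric by
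$(a^2-r^2)g_V+(b^2-r^2)g_H$. This tensor is smooth on $\{r>0\}\subset S^N$ and vanishes for small $r$.
So $g$ is a smooth metric on $S^N$.

Increasing $L$ only lengthens the rest at $P_-$ to the left of $x_0$. Hence on $[x_0,0]$ we have
$a=e^{-7L/8}\hat a$ and $b=e^{-L/2}\hat b$, with $\hat a,\hat b$ independent of $L$. On this interval, therefore,
$$\tau=e^{-3L/8}\,\hat a/\hat b\quad,\qquad\eps_m=C_m(L)\,w_m\quad,\qquad C_3(L)=\text{const}\cdot e^{-5L/8}\quad.$$
The constants $C_m(L)$ cancel in $A_m$, so \eqref{cheap} gives $A_m(f_i,h_i)\leq64\vartheta^2$ for every $L$.
The numbers $B(f_i,h_i)$ are proportional to $C_3(L)^2$. We now fix $L$ so large that $B(f_i,h_i)\leq64\vartheta^2$ for all $i$ and
\begin{equation}\label{tau}
\tau\leq1\quad,\qquad18\,\tau^2(\alpha-\beta)^2\leq1/16
\end{equation}
on $[x_0,0]$.

In fact \eqref{tau} then holds for all $x\leq0$. For $x\leq4-L$ we have $\tau=1$ and $\alpha=\beta$.
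On $[4-L,x_0]$ the function $z:=\beta-\alpha$ starts at zero and satisfies $0\leq\dot z\leq1/300$.
So $\dot\tau/\tau=-z\leq-300\,z\dot z$. This gives $\tau^2\leq\exp(-300z^2)$ and $18\tau^2z^2\leq18/300<1/16$.
In particular $a\leq b$ everywhere, as \eqref{ansatz} requires.

\medskip\noindent{\it Step 3: The curvature.}
By continuity it suffices to consider $0<t<\pi/2$. We begin with the eight-dimensional metric
$g_8:=\dd t^2+a^2g_V+b^2g_H$. From $x'=\cot t$ we compute
\begin{equation}\label{derivatives}
\frac{a'}{a}=\alpha\cot t\quad,\qquad-\frac{a''}{a}=\alpha+(\alpha-\alpha^2-\dot\alpha)\cot^2t\quad,\qquad
\tau'=\tau(\alpha-\beta)\cot t\quad.
\end{equation}
The first two formulas also hold with $b,\beta$ in place of $a,\alpha$.

For $x\leq4-L$ we have $a=b$, so $g_8$ is rotationally symmetric. Moreover $1/2\leq\beta\leq1$ and $\dot\beta\leq0$.
All sectional curvatures lie between the two numbers
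$$-\frac{b''}{b}\geq\beta\geq\frac12\qquad\text{and}\qquad
\frac{1-b'^2}{b^2}=\frac1{b^2}-\beta^2\cot^2t\geq\frac1{r^2}-\cot^2t=1\quad.$$

For $x\geq4-L$ we have $(\alpha,\beta)\in\mathcal R$ and $|\dot\alpha|,|\dot\beta|\leq1/32$, and we use Lemma \ref{curvature}.
At $x=4-L$ the function $ra/b^2$ equals $r/b\geq e^{3/2}>3$. From there on its logarithmic derivative
$1+\alpha-2\beta$ is positive. Hence
$$\frac1a\geq\frac1b\geq\frac{a}{b^2}\geq\frac3r\qquad\text{and}\qquad0\leq\frac{a'}a\,,\,\frac{b'}b\leq\frac1r\quad.$$
So each of the first three numbers in \eqref{five} is at least $(9/4-1)/r^2>1$.
Next, $\alpha-\alpha^2-\dot\alpha\geq7/64-1/32>1/16$, and the same holds for $\beta$.
By \eqref{tau} and \eqref{derivatives} the last two numbers in \eqref{five} are at least $\alpha$ and $\beta$, respectively.
Thus $g_8$ has $\sec\geq1/8$ everywhere.

Finally, $g=g_8+\varphi^2\bar g$ is a warped product with $\varphi=\cos t$.
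Split two tangent vectors as $W_i+F_i$, $i=1,2$, where $F_i$ is tangent to $S^j$ and $W_i$ is orthogonal to it.
Put $T:=W_1\otimes F_2-W_2\otimes F_1$. By \cite{bo} the unnormalized sectional curvature of the two vectors is
$$R_{g_8}(W_1,W_2,W_2,W_1)-\Big\langle\Big(\frac{\Hess\varphi}{\varphi}\otimes\mathrm{id}\Big)T,T\Big\rangle
+\frac{1-\varphi'^2}{\varphi^2}\,|F_1\wedge F_2|^2\quad.$$
The squared area that they span is $|W_1\wedge W_2|^2+|T|^2+|F_1\wedge F_2|^2$.
We have $(1-\varphi'^2)/\varphi^2=1$. The eigenvalues of $-\Hess\varphi/\varphi$ are $1$, $\tan t\cdot a'/a=\alpha$ and
$\tan t\cdot b'/b=\beta$, and all of them are at least $1/8$. Hence $g$ has $\sec\geq1/8$.
\end{proof}

Take $g$ and $f_i,h_i$ from Lemma \ref{model}. By \eqref{Qone}, Lemma \ref{pairing} and \eqref{dual} the metric $g$
has $\omega^q_k\leq c\vartheta$ for $q\in\{3,4,N-5,N-4\}$. The metric $g/8$ has $\sec\geq1$, and its frequencies are
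$\sqrt8$ times those of $g$. For small $\vartheta$ this proves (ii).

By \eqref{Qtwo} and Lemma \ref{pairing} the metric $g_\sigma$ has $\omega^q_k\leq c\vartheta$ for all $2\leq q\leq N-3$,
once $\sigma$ is small enough. It has $\sec>0$, and its diameter is at most $\pi$ because $g_\sigma\leq g$.
Rescaling to diameter one multiplies the frequencies by at most $\pi$. For small $\vartheta$ this proves (i).
\end{proof}

\subsection{Ricci-flat manifolds}

\begin{proof}[\bf Proof of Theorem \ref{ricciflat}]
It suffices to find six-dimensional Ricci-flat metrics on a fixed manifold, with constant volume and bounded diameters,
that carry linked pairs of rank $2$ with $Q\to0$. Indeed, the reversed pairs have rank $3$.
We then take the product with a fixed flat torus of dimension $N-6$ and apply Lemma \ref{product} to its parallel forms.
Lemma \ref{pairing} and a fixed rescaling finish the proof.

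Let $G_0,G_1$ be generic quartic polynomials and $G$ a generic quintic polynomial in the homogeneous
coordinates $z_0,\dots,z_4$, and consider
$$X_s:=\{z_0G_0+z_1G_1=sG\}\subset\CP^4\quad.$$
For small $s\neq0$ these are smooth, mutually diffeomorphic Calabi-Yau threefolds.
The singular set of $X_0$ consists of the $16$ points where $z_0=z_1=G_0=G_1=0$; compare \cite{cgh}.
At each of them $G\neq0$, and in an affine chart the functions $y=(z_0,z_1,G_0/G,G_1/G)$ are local coordinates.
In these coordinates $X_s$ is given by $y_1y_3+y_2y_4=s$, so the singular points are nodes.
Let $X_0^*$ be the regular part of $X_0$. Let $g_s$ be Yau's Ricci-flat K\"ahler metric on $X_s$ in the hyperplane class.
Its volume does not depend on $s$. Theorem \ref{cy} bounds the diameters and provides a limit metric $g_0$ on $X_0^*$.

The formula
$$\pi:=[z_0:z_1]=[-G_1:G_0]$$
defines a holomorphic map $\pi:X_0^*\to\CP^1$. Let $v$ now denote the pullback of an area form under $\pi$.
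We fix one node and a small $R>0$, and we put $U_s:=X_s\cap\{|y|<R\}$ and $U_0^*:=U_0\setminus\{0\}$.
On $U_0^*$ the map $\pi=[y_1:y_2]=[-y_4:y_3]$ is a fibre bundle whose fibre is a punctured ball in $\cz^2$.
By the Gysin sequence $\pi^*$ is injective on $H^2$. So $v$ is not exact on $U_0^*$.
By Poincar\'e duality there is a closed $4$-form $\Theta$ with compact support in $U_0^*$ and
\begin{equation}\label{link}
\int v\wedge\Theta=1\quad.
\end{equation}

Near every node we use the cone coordinates $(0,1)\times\Sigma$ of Theorem \ref{cy} (ii).
There $v$ is cohomologous to the pullback of a closed form on $\Sigma$. After adding an exact form on $X_0^*$,
which does not affect \eqref{link}, we may assume that $v$ equals this pullback for $\rho\leq1/2$.
Then $|v|\leq C\rho^{-2}$, and the volume element is at most $C\rho^5$ times that of the product $(0,1)\times\Sigma$.
So the scalar medium in this case is $\rho^{-4}\rho^5=\rho$.

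Let $\chi_0$ be a smooth function with $\chi_0=1$ on $(-\infty,1]$ and $\chi_0=0$ on $[2,\infty)$.
For large $\ell$ put $\chi_\ell:=\chi_0(-\ell^{-1}\log\rho)$ near the nodes and $\chi_\ell:=1$ elsewhere.
Then $\chi_\ell$ has compact support in $X_0^*$ and equals one on $\supp\Theta$. With constants independent of $\ell$,
\begin{equation}\label{log}
\norm{\dd(\chi_\ell v)}_{g_0}^2\leq C\int_{e^{-2\ell}}^{e^{-\ell}}\frac{1}{\ell^2\rho^2}\,\rho\,\dd\rho=\frac C\ell\quad.
\end{equation}

Fix $\ell$. For small $s\neq0$ we transport $\chi_\ell v$ and $\Theta$ to $X_s$ by the embeddings $\Phi_s$ of Theorem \ref{cy} (i)
and extend them by zero. Call the results $E_s$ and $\Theta_s$. The form $\Theta_s$ is closed and has compact support in $U_s$.
The Milnor fibre $U_s$ is homotopy equivalent to $S^3$. So $H^2(U_s)=0$, and by Poincar\'e duality $H^4_c(U_s)=0$.
Hence $\Theta_s=\dd\Psi_s$ for a $3$-form $\Psi_s$ on $X_s$.
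By \eqref{link} we have $|\int E_s\wedge\dd\Psi_s|=1$. The convergence of the metrics and \eqref{log} give
$$\lim_{s\to0}Q(E_s,\Psi_s)=\norm{\dd(\chi_\ell v)}_{g_0}\norm{\Theta}_{g_0}\leq C\ell^{-1/2}\quad.$$
Since $\ell$ is arbitrary, we obtain the required pairs along a sequence $s\to0$.
\end{proof}

\appendix

\section{Appendix}

\subsection{A curvature estimate}

We use the standard formulas for Riemannian submersions from \cite[Chapter 9]{besse}.

\begin{lem}\label{curvature}
Let $0<a\leq b$ be smooth functions on an interval $I$, and let $\tau:=a/b$. Then every sectional curvature of the metric
$\dd t^2+a^2g_V+b^2g_H$ on $I\times S^7$ is at least the minimum of the five numbers
\begin{equation}\label{five}
\frac{1}{2b^2}-\frac{b'^2}{b^2}\;,\qquad\frac{a^2}{b^4}-\frac{a'b'}{ab}\;,\qquad\frac{1}{4a^2}-\frac{a'^2}{a^2}\;,\qquad
-\frac{a''}{a}-18\tau'^2\;,\qquad-\frac{b''}{b}\;,
\end{equation}
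evaluated at the same $t$.
\end{lem}

\begin{proof}
Every plane is spanned by vectors $z_1$ and $z_2+s\,\partial_t$, where $s\in\rz$ and $z_1,z_2$ are tangent to the slice.
Write $z_i=X_i+U_i$ with $X_i$ horizontal and $U_i$ vertical, and put
$$\kappa:=|X_1\wedge X_2|\quad,\qquad\mu:=|X_1\wedge U_2+U_1\wedge X_2|\quad,\qquad\nu:=|U_1\wedge U_2|\quad.$$
All lengths refer to the given metric. Then
\begin{equation}\label{area}
|z_1\wedge(z_2+s\,\partial_t)|^2=\kappa^2+\mu^2+\nu^2+s^2|U_1|^2+s^2|X_1|^2\quad.
\end{equation}

We start with the intrinsic curvature $R^t$ of the slice. If $\tau<1$, the slice is the quotient of the product of
round spheres $S^7(b)\times S^3(\varrho)$ by the diagonal action of $S^3$, where $\varrho^2=a^2/(1-\tau^2)$.
The horizontal lift of $X+U$ has first component $X+\tau^2U$, whose vertical part has length $\tau|U|$ in $S^7(b)$.
Its second component is linear in $U$ and has length $(1-\tau^2)^{1/2}|U|$.
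By O'Neill's formula the curvature of the quotient is at least that of the lifts, so
\begin{align*}
R^t(z_1,z_2,z_2,z_1)&\geq\frac{\kappa^2+\tau^2\mu^2+\tau^4\nu^2}{b^2}+\frac{(1-\tau^2)^3}{a^2}\,\nu^2\\
&\geq\frac{\kappa^2}{b^2}+\frac{a^2}{b^4}\,\mu^2+\frac{\nu^2}{4a^2}\quad.
\end{align*}
The last step uses $\tau^6+(1-\tau^2)^3\geq1/4$. For $\tau=1$ the slice is round and the same bound is obvious.

Let $P$ be the vertical projection. The shape operator of the slice is
$$S=\frac{b'}{b}\,\mathrm{id}+\frac{\tau'}{\tau}\,P\quad,$$
with eigenvalue $b'/b$ on horizontal and $a'/a$ on vertical vectors. The Gauss equation and the radial curvature equation give
\begin{align}
R(z_1,z_2,z_2,z_1)&\geq\frac{1-b'^2}{b^2}\,\kappa^2+\Big(\frac{a^2}{b^4}-\frac{a'b'}{ab}\Big)\mu^2
+\frac{1/4-a'^2}{a^2}\,\nu^2\quad,\label{gauss}\\
R(z_1,\partial_t,\partial_t,z_1)&=-\frac{a''}{a}\,|U_1|^2-\frac{b''}{b}\,|X_1|^2\quad.\label{radial}
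\end{align}

For the mixed term let $\nabla$ be the connection of the slice. Let $\mathcal A_XY=\frac12P[X,Y]$ be O'Neill's tensor
of the Hopf fibration on horizontal vectors. It is skew-symmetric and does not depend on $a,b$.
For the round metric the components of $\mathcal A_XY$ are, up to sign, the scalar products of $Y$ with the three imaginary
quaternionic multiples of $X$. So there $|\mathcal A_XY|\leq|X\wedge Y|$, and in our metric
$$|\mathcal A_{X_1}X_2|\leq\frac{a}{b^2}\,\kappa\quad.$$
The fibres are totally geodesic in the slice, which gives $\nabla_UP=0$ for vertical $U$.
For horizontal $X$ the symmetric map $\nabla_XP$ interchanges horizontal and vertical vectors, and
$(\nabla_XP)Y=-\mathcal A_XY$ for horizontal $Y$. Hence
$$\skp{(\nabla_{z_1}P)z_2}{z_1}=-\skp{\mathcal A_{X_1}X_2}{U_1}\quad,\qquad
\skp{(\nabla_{z_2}P)z_1}{z_1}=2\skp{\mathcal A_{X_1}X_2}{U_1}\quad.$$
By the Codazzi equation
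$$|R(z_1,z_2,\partial_t,z_1)|=\big|\skp{(\nabla_{z_1}S)z_2-(\nabla_{z_2}S)z_1}{z_1}\big|
\leq3\,\frac{|\tau'|}{\tau}\,\frac{a}{b^2}\,\kappa|U_1|=3\,\frac{|\tau'|}{b}\,\kappa|U_1|\quad,$$
and therefore
\begin{equation}\label{codazzi}
|2s\,R(z_1,z_2,\partial_t,z_1)|\leq\frac{\kappa^2}{2b^2}+18\,\tau'^2s^2|U_1|^2\quad.
\end{equation}
We expand $R(z_1,z_2+s\,\partial_t,z_2+s\,\partial_t,z_1)$ and insert \eqref{gauss}, \eqref{radial} and \eqref{codazzi}.
The result is at least the sum of the five terms in \eqref{area}, each multiplied by the corresponding number in \eqref{five}.
\end{proof}

\subsection{Collapsing circle actions}

We need the following case of a theorem of Lott \cite[Theorem 1]{lottremark}.

\begin{theo}\label{lott}
Let the circle act isometrically on a closed connected Riemannian manifold $(F,g)$, and suppose that the map
$H^p(F/S^1;\rz)\to H^p(F;\rz)$ is not injective. Then the smallest eigenvalue of the Hodge Laplacian of $g_\sigma$
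on exact $p$-forms tends to zero as $\sigma\to0$.
\end{theo}

\begin{lem}\label{factor}
Let $\bar g_\sigma$ be the metrics on $S^j$ from the proof of Theorem \ref{sphere}, and let $2\leq q\leq j+5$.
Then there is a $p$ with $q-p\in\{2,3,4,5\}$ such that the smallest eigenvalue of $\bar g_\sigma$ on $p$-forms,
zero included, tends to zero as $\sigma\to0$.
\end{lem}

\begin{proof}
For $p=0$ and $p=j$ there are harmonic forms. If $j$ is odd, the orbit space is $\CP^{(j-1)/2}$, and
Theorem \ref{lott} applies for $p=2,4,\dots,j-1$. If $j\geq2$ is even, the orbit space is the suspension of $\CP^{j/2-1}$,
and it applies for $p=3,5,\dots,j-1$. In both cases the admissible ranks run from $0$ to $j$ in steps of at most three.
\end{proof}

\subsection{Degenerating Calabi-Yau metrics}

Part (i) of the next theorem is due to Rong and Zhang \cite{rz}, and part (ii) to Hein and Sun \cite{hs}.
We state only the special cases that we use.

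\begin{theo}\label{cy}
Let $X_s\subset\CP^4$ be a holomorphic family of quintics over a small disc. Suppose that $X_s$ is smooth for $s\neq0$ and
that $X_0$ has only nodes. For $s\neq0$ let $g_s$ be the Ricci-flat K\"ahler metric in the hyperplane class.
Then there is a Ricci-flat K\"ahler metric $g_0$ on the regular part $X_0^*$ with the following properties.
\begin{itemize}
\item[\rm\bf (i)] The diameter of $(X_s,g_s)$ stays bounded as $s\to0$. For every relatively compact open set $K\subset X_0^*$
there is, for small $s$, a smooth family of embeddings $\Phi_s:K\to X_s\subset\CP^4$ such that $\Phi_0$ is the inclusion and
$\Phi_s^*g_s\to g_0$ locally uniformly.
\item[\rm\bf (ii)] Every node has a punctured neighbourhood diffeomorphic to $(0,1)\times\Sigma$, with a closed
five-dimensional manifold $\Sigma$ and the node at $\rho=0$, on which $g_0$ is uniformly equivalent to a cone metric
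$\dd\rho^2+\rho^2g_\Sigma$.
\end{itemize}
\end{theo}

\section{Translation to the language of the Hodge Laplacian}

Let $\lambda^q_k$ be the $k$-th positive eigenvalue of the Hodge Laplacian on $q$-forms. Then
$\lambda^q_k\leq(\omega^q_k)^2$ and $\lambda^q_k\leq(\omega^{q-1}_k)^2$.
We apply Theorem \ref{sphere} with $k=n$ and $\eta=1/n$ for $n\in\nz$, and we apply Theorem \ref{ricciflat} as it stands.
This gives the following two statements.

\begin{theo}\label{spherehodge}
For $N\geq8$ there is a sequence of metrics on $S^N$ with $\sec>0$ and $\diam=1$ along which $\lambda^q_k\to0$
for all $k\in\nz$ and all $2\leq q\leq N-2$. There is also a sequence with $\sec\geq1$ along which this holds
for all $k\in\nz$ and all $q\in\{3,4,5,N-5,N-4,N-3\}$.
\end{theo}

\begin{theo}
For $N\geq6$ and $2\leq q\leq N-2$ there is no positive lower bound for $\lambda^q_1$ in terms of $N$,
an upper bound for the diameter, a lower bound for the volume and a two-sided bound for the Ricci curvature.
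\end{theo}

For a fixed dimension $N\geq8$, bounded diameter and $2\leq q\leq N-2$ the picture is thus as follows.
\begin{center}
\begin{tabular}{|l||c|c|}
\hline
lower bound for & Betti number $b_q$ & number of eigenvalues in $(0,\Lambda]$\\
\hline\hline
curvature operator & bounded & bounded \cite{berard}\\
\hline
sectional curvature & bounded \cite{gromov} & unbounded for every $\Lambda>0$\\
\hline
\end{tabular}
\end{center}

\begin{rem}
By the min-max principle, Theorem \ref{spherehodge} also says that the Maxwell estimate
$\norm{E}\leq c\big(\norm{\dd E}+\norm{\delta E}\big)$ is not uniform on positively curved spheres of diameter one.
Whatever numbers $c$ and $k$ are given, on one of these spheres it fails on every space of $q$-forms of codimension $k$,
for all $2\leq q\leq N-2$.
\end{rem}

\end{document}
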